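\documentclass[11pt]{llncs}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{geometry}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newtheorem{hypo}{Hypothesis}

\title{Tight Bin Packing Lower Bounds via\\ Disjoint Subset Sum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\sloppy
\maketitle

\begin{abstract}
Given $n$ integers and a capacity $T$, the $k$-Bin Packing problem asks whether the integers can be split into $k$ groups of sum at most $T$ each. A dynamic program from the 1960s solves it in time $O(nT^{k-1})$, and Bringmann, D\"urr and W\k{e}grzycki asked whether the exponent $k-1$ is optimal. We prove that no algorithm runs in time $n^{O(1)}\cdot T^{k-1-\eps}$, for any $k\ge 2$ and $\eps>0$, assuming a weak form of the Hyperclique Hypothesis. This assumption is implied by SETH, and it is not known to be affected by the recently announced refutation of ETH. The previous bound was $T^{\Omega(k)}$, under ETH. As consequences we obtain tight exponents for several scheduling problems on $k$ identical machines, among them makespan minimization and its approximation schemes. The reduction is a nested version of the average-free selection gadget that Abboud, Bringmann, Hermelin and Shabtay designed to merge Subset Sum instances.
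\end{abstract}

\section{Introduction}

Bin Packing is among the oldest and best studied problems of combinatorial optimization: Given $n$ positive integers\footnote{Throughout the paper, the integers of an instance need not be distinct.} and a capacity $T$, decide whether the integers can be distributed over $k$ bins so that no bin receives a sum larger than $T$. We speak of $k$-Bin Packing when the number of bins is fixed. In the language of scheduling this is $P_k||C_{max}$, makespan minimization on $k$ identical machines, and it is a special case of most problems on parallel machines. The goal of this paper is to determine its pseudo-polynomial complexity.

It is enough to keep track of the loads of $k-1$ bins, and so dynamic programming solves the problem in time $O(nT^{k-1})$~\cite{LM69,Rothkopf66}. The exponent has not been lowered in sixty years. For $k=2$ the problem is equivalent to Subset Sum, and Abboud, Bringmann, Hermelin and Shabtay~\cite{ABHS19} showed that a smaller exponent would contradict the Strong Exponential Time Hypothesis (SETH). For large $k$, Jansen, Kratsch, Marx and Schlotter~\cite{JKMS13} excluded time $(nT)^{o(k/\log k)}$ under the Exponential Time Hypothesis (ETH). The logarithmic gap was closed this year by Bringmann, D\"urr and W\k{e}grzycki.

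\begin{theorem}[Hardness of Bin Packing under ETH~\cite{BDW26}]
\label{thm:BDW}
Assuming ETH, $k$-Bin Packing has no algorithm with running time $2^{o(n)}\cdot T^{o(k)}$.
\end{theorem}

Theorem~\ref{thm:BDW} leaves the constant in the exponent undetermined. It is consistent, for instance, with time $n^{O(1)}\cdot T$ for three bins. The same authors obtained the exact exponent under SETH for scheduling problems that have release dates, due dates or weights. For Bin Packing itself they posed it as an open problem to show, under SETH or another popular hypothesis, that the exponent $k-1$ is optimal. They also identified the obstacle: an item changes the load of only one bin, so it is hard to pass information between bins without wasting bits of~$T$.

The choice of hypothesis has since become important. Subexponential algorithms for 3-SAT were announced in October 2026 (see~\cite{OpenAI26} and the account in~\cite{Molter26}). If they are correct, then ETH and SETH are false, and all the bounds above lose their premise. We therefore start from a weaker assumption, and we state the main result as an unconditional reduction.

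\subsection{A Tight Bound for Disjoint Subset Sum}

We work with the following problem, which we call \emph{$s$-Disjoint Subset Sum}: Given $n$ positive integers and targets $t_1,\ldots,t_s$, decide whether there are $s$ pairwise disjoint subsets of the integers whose sums are $t_1,\ldots,t_s$. We write $t=\max_c t_c$. The problem can be solved in randomized time $\widetilde O(n+t^s)$~\cite{APPV23}. It reduces to Bin Packing with $s+1$ bins, where the extra bin takes the unused integers.

Our source of hardness is \emph{$(h,K)$-Hyperclique}: Given an $h$-uniform hypergraph on $N$ vertices, decide whether there are $K$ vertices every $h$ of which form an edge. Here $K\ge h\ge 2$ are constants. The Hyperclique Hypothesis~\cite{LVW18} states that for $K>h\ge 3$ there is no $O(N^{K-\eps})$-time algorithm. We need only the following weak form.

\begin{hypo}[Weak Hyperclique Hypothesis]
\label{hyp}
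For every $\gamma<1$ there is an $h$ such that, for infinitely many $K$, $(h,K)$-Hyperclique cannot be solved in time $O(N^{\gamma K})$.
\end{hypo}

Hypothesis~\ref{hyp} also follows from SETH, and from the assumption that Max-3-SAT on $n$ variables, with any number of clauses, has no $O(2^{(1-\eps)n})$-time algorithm.\footnote{Both implications are standard~\cite{LVW18,Williams05}. Split the variables into $K$ equal parts and create a vertex for each assignment to a part. For $h$-SAT, join $h$ vertices from different parts if together they falsify no clause. For Max-3-SAT, charge each clause to one triple of parts that contains its variables, and try the polynomially many ways of prescribing the number of satisfied clauses for every triple.} We know of no algorithm that contradicts it. The new SAT algorithms are not known to give a subexponential speedup even for dense instances of ordinary Clique~\cite{Molter26}. See~\cite{Chukhin26} for recent constant-depth lower bounds for Hyperclique.

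Our main result spreads the $K\log N$ bits of a hyperclique over the $s$ targets with almost no loss.

\begin{theorem}[Hardness of Disjoint Subset Sum]
\label{thm:main}
For all $s\ge 1$, $h\ge 2$ and $\eps>0$ there is a constant $C$ such that the following holds for every fixed $K\ge h$. Given an instance of $(h,K)$-Hyperclique on $N$ vertices, one can construct in time $O(N^C)$ a list of $s$-Disjoint Subset Sum instances, each with $O(N^C)$ integers and with targets
\[
t=O\big(N^{(1+\eps)K/s+C}\big),
\]
such that the hypergraph has a $K$-hyperclique if and only if the list contains a yes-instance.
\end{theorem}

The factors hidden by $O(\cdot)$ may depend on $K$, but $C$ does not. Letting $K$ grow thus gives the following.

\begin{corollary}
\label{cor:exponent}
Suppose that $s$-Disjoint Subset Sum can be solved in time $n^{O(1)}\cdot t^{\gamma s}$ for some $s\ge 1$ and $\gamma\ge 0$. Then for every $\gamma'>\gamma$, every $h\ge 2$ and all sufficiently large $K$, $(h,K)$-Hyperclique can be solved in time $O(N^{\gamma' K})$. In particular, Hypothesis~\ref{hyp} excludes time $n^{O(1)}\cdot t^{s-\eps}$ for all $s\ge 1$ and $\eps>0$.
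\end{corollary}

The proof starts from the gadget by which Abboud, Bringmann, Hermelin and Shabtay~\cite{ABHS20} merge many Subset Sum instances into one. There a selector item names an instance, a counting block fixes the number of other items, and a verification block forces all these items to come from the named instance. The verification uses labels from an average-free set of Behrend~\cite{Behrend46}; earlier uses of such sets in reductions include~\cite{ABHS19,ALW14,JKMS13}. A Behrend label is a vector of digits, and the reason that the gadget is cheap is convexity: one linear equation per digit, together with a single quadratic equation for the whole vector, forces many labels to coincide.

With several bins, a label occupies its full length in any bin that receives the item, and this we cannot afford. We keep the selector and the two kinds of equations, but we write each digit in unary. The items of a digit are arranged in levels. If the bin that owns the digit selects the value $y$, then it must absorb all levels below $y$, and all levels above $y$ must stay unused. Exactly one level remains available to the other bins, and its items contribute the same amount to the verification block whatever $y$ is. In this way one bin selects the instance on which the others continue, while they keep digits of their own in the same bit positions. We nest this selection a constant number of times. The result can test any constraint that reads one digit at each depth, and a batch code~\cite{IKOS04} brings the constraints of Hyperclique into this form.

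\subsection{Packing and scheduling lower bounds}

Corollary~\ref{cor:exponent} determines the exponent of Bin Packing and of several scheduling problems, which are defined in Section~\ref{sec:apps}. We write $P$ for the total processing time of the jobs. The degree of the polynomial $n^{O(1)}$ may depend on $k$ and $\eps$.

\begin{theorem}
\label{thm:apps}
Assume Hypothesis~\ref{hyp}, and let $k\ge 2$ and $\eps>0$.
\begin{itemize}
\item $k$-Bin Packing has no $n^{O(1)}\cdot T^{k-1-\eps}$-time algorithm.
\item $P_k||C_{max}$,\; $P_k||C_{min}$,\; $P_k|d_j=d|\sum U_j$\; and\; $P_k||\sum p_jC_j$ have no $n^{O(1)}\cdot P^{k-1-\eps}$-time algorithms.
\item $P_k||C_{max}$ has no $(1+\delta)$-approximation scheme with running time $n^{O(1)}\cdot(1/\delta)^{k-1-\eps}$.
\item $P_k|d_j=d|\sum p_jU_j$ has no $n^{O(1)}\cdot P^{k-\eps}$-time algorithm.
\end{itemize}
\end{theorem}

For $\eps=0$, each of these running times is achieved by classical dynamic programming~\cite{LM69,Rothkopf66,Sahni76}. The scheduling problems in the list include special cases of $P_k|r_j|C_{max}$, $P_k||\sum U_j$, $P_k||\sum w_jC_j$ and $P_k||\sum p_jU_j$. Hence the exponents that~\cite{BDW26} derived from SETH for these four problems already hold under Hypothesis~\ref{hyp}, and they hold without release dates, with a common due date, and with weights equal to processing times.

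In one respect our bounds are weaker than those of~\cite{BDW26}. Their results, and the wording of their question, allow a factor $2^{o(n)}$ in the running time, which goes back to the sparsification of SAT formulas. We allow an arbitrary polynomial in~$n$.

Finally, the case $h=2$ gives a counterpart of Theorem~\ref{thm:BDW} that relies only on the hardness of finding cliques in graphs.

\begin{corollary}
\label{cor:unary}
If Bin Packing with $k$ bins can be solved in time $f(k)\cdot(nT)^{o(k)}$ for some function $f$, then for every $\gamma>0$ and all sufficiently large $K$, one can decide in time $O(N^{\gamma K})$ whether an $N$-vertex graph has a $K$-clique.
\end{corollary}

\section{Hyperclique Hardness of Disjoint Subset Sum}

This section proves Theorem~\ref{thm:main}. We pass through a constraint satisfaction problem whose variables are arranged in layers with rapidly shrinking domains. Section~\ref{sec:pack} reduces this problem to Disjoint Subset Sum, and Section~\ref{sec:code} reduces Hyperclique to it. We write $[m]=\{1,\ldots,m\}$, and $\mathbf 1[\cdot]$ for the indicator of a condition.

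\subsection{Main construction}

\begin{definition}[Layered CSP]
An instance with $m$ layers and $s$ owners has, for each $j\in[m]$, integers $d_j\ge 1$ and $r_j\ge 2$ and a set of variables
\[
V_j=\{v_{j,b,p} : b\in[s],\ 0\le p<d_j\}
\]
with domain $\{0,\ldots,r_j-1\}$. We say that $b$ \emph{owns} $v_{j,b,p}$, and we let $V=\bigcup_j V_j$. The \emph{literals} of layer $j$ are the pairs in $\Lambda_j=V_j\times\{0,\ldots,r_j-1\}$. The instance also specifies a set $F$ of \emph{forbidden} tuples in $\Lambda=\Lambda_1\times\cdots\times\Lambda_m$.

A literal $(v,a)$ is \emph{true} under an assignment $y$ if $y_v=a$. The assignment is \emph{satisfying} if no forbidden tuple consists of true literals only.
\end{definition}

With each layer we associate the two numbers
\[
H_j=2\cdot\prod_{i<j}|V_i|\cdot\prod_{i>j}|\Lambda_i|
\qquad\text{and}\qquad
R_j=r_j\cdot(2^s d_jH_j)^s .
\]
The two steps of the reduction are as follows. In the first, note that layer $j$ has $sd_j$ variables while the targets pay for only $d_j$ of them.

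\begin{theorem}
\label{thm:pack}
Fix $m$ and $s$. Given a Layered CSP instance with $m$ layers and $s$ owners, one can construct in time $|\Lambda|^{O(1)}$ a list of $s$-Disjoint Subset Sum instances, each with $O(|\Lambda|)$ integers and with targets at most
\[
2^{|V|}\cdot|\Lambda|^{O(1)}\cdot\prod_{j=1}^m R_j^{d_j},
\]
such that the given instance is satisfiable if and only if the list contains a yes-instance. All hidden constants depend only on $m$ and $s$.
\end{theorem}

\begin{theorem}
\label{thm:code}
For all $s\ge 1$, $h\ge 2$ and $\eta>0$ there are constants $m$ and $C_0$ such that the following holds for every fixed $K\ge h$. An instance of $(h,K)$-Hyperclique on $N$ vertices can be transformed in time $O(N^{C_0})$ into an equivalent Layered CSP instance with $m$ layers and $s$ owners in which
\begin{enumerate}
\item[(a)] $|V|=O(1)$ and $|\Lambda|=O(N^{C_0})$,
\item[(b)] $\prod_{i>j}r_i\le r_j^{\eta}$ for all $j\in[m]$, and
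\item[(c)] $\prod_{j} r_j^{sd_j}\le N^{(1+\eta)K+C_0}$.
\end{enumerate}
\end{theorem}

\begin{proof}[of Theorem~\ref{thm:main}]
Choose $\eta>0$ with $(1+s\eta)(1+\eta)\le 1+\eps$. Apply Theorem~\ref{thm:code} and then Theorem~\ref{thm:pack}. By (a), the running time, the number of integers and the factor $2^{|V|}|\Lambda|^{O(1)}$ are all $O(N^{C_1})$ for a constant $C_1$ that depends only on $s$, $h$ and $\eta$. By (a) and (b) we have $H_j=O(r_j^\eta)$, and therefore $R_j=O(r_j^{1+s\eta})$. Since each $d_j$ is a constant, (c) gives
\[
\prod_j R_j^{d_j}=O\Big(\prod_j r_j^{(1+s\eta)d_j}\Big)=O\big(N^{(1+\eps)K/s+(1+s\eta)C_0/s}\big).
\]
The theorem follows with $C=C_1+(1+s\eta)C_0$. \qed
\end{proof}

\begin{proof}[of Corollary~\ref{cor:exponent}]
Let the assumed algorithm run in time $O(n^a t^{\gamma s})$. Choose $\eps>0$ with $(1+\eps)\gamma<\gamma'$, and run the algorithm on each of the $O(N^C)$ instances of Theorem~\ref{thm:main}. The total time is
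\[
O\big(N^{(1+a+\gamma)C+(1+\eps)\gamma K}\big).
\]
As $C$ is independent of $K$, the exponent is at most $\gamma'K$ once $K$ is large enough. If $\gamma<1$, then we may take the same $\gamma'<1$ for every $h$, which contradicts Hypothesis~\ref{hyp}. \qed
\end{proof}

\subsection{From Layered CSP to Disjoint Subset Sum}
\label{sec:pack}

We now prove Theorem~\ref{thm:pack}. We first describe the items as vectors of non-negative integers, whose entries we call \emph{blocks}, and turn them into integers at the end. A \emph{packing} puts each item into one of the bins $1,\ldots,s$ or leaves it unused. The \emph{load} of a bin is the sum of its items.

\subsubsection{Weights.}
For each layer $j$, choose distinct primes $q_{j,1},\ldots,q_{j,s}$ in the interval $(d_jH_j,\,2^sd_jH_j]$. They exist by Bertrand's postulate. Put
\[
\theta_{j,b}=\prod_{b'\ne b}q_{j,b'}
\qquad\text{and}\qquad
\omega_v=\theta_{j,b}\cdot R_j^{\,p}\quad\text{for } v=v_{j,b,p}.
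\]
Since $\theta_{j,b}\le(2^sd_jH_j)^{s-1}$ and $s<2^s$, we have
\begin{equation}
\label{eq:radix}
r_jH_j\sum_{b\in[s]}\theta_{j,b}<R_j .
\end{equation}
Thus $s$ variables with different owners share each digit in base $R_j$. The next lemma shows that a bin can tell them apart, provided that it holds few items of the variables it does not own.

\begin{lemma}
\label{lem:digits}
Let $j\in[m]$ and $c\in[s]$. Let $(\Delta_v)_{v\in V_j}$ be integers with $|\Delta_v|\le r_jH_j$ for all $v$, and with $|\Delta_v|\le d_jH_j$ for all $v$ not owned by $c$. If $\sum_v\omega_v\Delta_v=0$, then $\Delta_v=0$ for all $v$.
\end{lemma}

\begin{proof}
Write $\Delta_{b,p}$ for the number belonging to $v_{j,b,p}$, and let $E_p=\sum_b\theta_{j,b}\Delta_{b,p}$. Then $\sum_p E_pR_j^{\,p}=0$, and $|E_p|<R_j$ by~\eqref{eq:radix}. The first non-zero $E_p$ would be a multiple of $R_j$, so all $E_p$ vanish. Now fix $p$ and let $b\ne c$. The prime $q_{j,b}$ divides $\theta_{j,b'}$ exactly when $b'\ne b$, and so it divides $\Delta_{b,p}$. As $|\Delta_{b,p}|\le d_jH_j<q_{j,b}$, we get $\Delta_{b,p}=0$. The equation $E_p=0$ then gives $\Delta_{c,p}=0$ as well. \qed
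\end{proof}

\subsubsection{Items.}
For each $\lambda\in\Lambda$ there are two \emph{tuple items}, $(\lambda,0)$ and $(\lambda,1)$. For each literal there is one \emph{selector}. The number of items is $n=2|\Lambda|+\sum_j|\Lambda_j|\le(m+2)|\Lambda|$. Fix a bijection $\iota\colon V\to\{0,\ldots,|V|-1\}$. The blocks are given by the following table, in which $j$ ranges over $[m]$ and $b$ over $[s]$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\setlength{\tabcolsep}{7pt}
\begin{tabular}{l|l|l}
Block & Tuple item $(\lambda,\xi)$ with $\lambda_j=(v,a)$ & Selector of $(v,a)$\\ \hline
counting $(j,b)$ & $\mathbf 1[b\text{ owns }v]$ & $0$\\
level $(j,b)$ & $\mathbf 1[b\text{ owns }v]\cdot a$ & $0$\\
verification $j$ & $\omega_v$ & $\mathbf 1[v\in V_j]\cdot H_j(r_j-1-a)\,\omega_v$\\
first moment $j$ & $0$ & $\mathbf 1[v\in V_j]\cdot a$\\
second moment $j$ & $0$ & $\mathbf 1[v\in V_j]\cdot\binom a2$\\
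selector count & $0$ & $1$\\
name & $0$ & $2^{\iota(v)}$\\
penalty & $1$ if $\lambda\in F$, and $2\xi$ otherwise & $0$
\end{tabular}
\end{center}

Note that the two items of a tuple have total penalty $2$, whether or not the tuple is forbidden.

\subsubsection{Canonical packings.}
An assignment $y$ defines a packing $\pi_y$ as follows.
\begin{itemize}
\item The selector of $(v,y_v)$ goes to the bin that owns $v$. All other selectors are unused.
\item Suppose that $\lambda$ has a false literal, and let $(v,a)$ be the first one. If $a<y_v$, then both items of $\lambda$ go to the bin that owns $v$. If $a>y_v$, then both are unused.
\item If all literals of $\lambda$ are true, then $(\lambda,0)$ goes to bin $1$ and $(\lambda,1)$ is unused.
\end{itemize}
We call the tuples of the last kind \emph{true}. There are $U=\prod_j|V_j|$ of them.

\subsubsection{Targets.}
The \emph{profile} of $y$ consists of the $2ms$ numbers
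\[
\mu_{j,b}=\sum_{p}y_{v_{j,b,p}}
\qquad\text{and}\qquad
\nu_{j,b}=\sum_{p}\binom{y_{v_{j,b,p}}}{2}.
\]
They satisfy $0\le\mu_{j,b}<n$ and $0\le\nu_{j,b}<n^2$. We create one instance for each of the $n^{3ms}$ choices of integers $(\mu,\nu)$ in these ranges. For such a choice, and for $j\in[m]$ and $c\in[s]$, define the integers
\[
\sigma_{j,c}=\frac{1}{|\Lambda_j|}\sum_{i<j}H_i\mu_{i,c}
\qquad\text{and}\qquad
\tau_{j,c}=\frac{1}{|V_j|}\Big(\mathbf 1[c=1]\cdot U+\sum_{i>j}H_i\mu_{i,c}\Big).
\]
The target of bin $c$ has the following blocks.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\setlength{\tabcolsep}{7pt}
\begin{tabular}{l|l}
Block & Target of bin $c$\\ \hline
counting $(j,b)$ & $d_jr_j\sigma_{j,c}+\mathbf 1[b=c]\cdot H_j\mu_{j,b}+d_j\tau_{j,c}$\\
level $(j,b)$ & $d_j\binom{r_j}{2}\sigma_{j,c}+\mathbf 1[b=c]\cdot H_j\nu_{j,b}+\mu_{j,b}\tau_{j,c}$\\
verification $j$ & $\sum_{v\in V_j}\omega_v\big(r_j\sigma_{j,c}+\mathbf 1[c\text{ owns }v]\cdot H_j(r_j-1)+\tau_{j,c}\big)$\\
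first moment $j$ & $\mu_{j,c}$\\
second moment $j$ & $\nu_{j,c}$\\
selector count & $|V|/s$\\
name & $\sum_{v\text{ owned by }c}2^{\iota(v)}$\\
penalty & $\sum_i H_i\mu_{i,c}$
\end{tabular}
\end{center}

\begin{lemma}
\label{lem:complete}
Let $y$ be an assignment with profile $(\mu,\nu)$. The loads of $\pi_y$ equal the targets for $(\mu,\nu)$, except that the penalty of bin $1$ exceeds its target by the number of true tuples that are forbidden.
\end{lemma}

\begin{proof}
Fix a bin $c$, and consider its tuple items whose first false literal lies in layer $i$. They form a product set. Such an item has an arbitrary true literal in each layer before $i$. In layer $i$ it has one of the $\mu_{i,c}$ literals $(v,a)$ for which $c$ owns $v$ and $a<y_v$. Its later literals and its bit $\xi$ are arbitrary. The size of this set is therefore $H_i\mu_{i,c}$.

Now fix a layer $j$. For $i<j$, the $j$-th literals of these items are spread evenly over $\Lambda_j$. For $i>j$, they are spread evenly over the $|V_j|$ true literals of layer $j$, and so are the $j$-th literals of the $U$ items of true tuples in bin $1$. Hence the number of tuple items in bin $c$ with $j$-th literal $(v,a)$ is
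\begin{equation}
\label{eq:count}
\sigma_{j,c}+\mathbf 1[c\text{ owns }v\text{ and }a<y_v]\cdot H_j+\mathbf 1[a=y_v]\cdot\tau_{j,c}.
\end{equation}
Summing~\eqref{eq:count} over the literals whose variable is owned by $b$ gives the target of the counting block $(j,b)$. Weighting each term by $a$, and using $\sum_{a<y_v}a=\binom{y_v}{2}$, gives the target of the level block $(j,b)$.

In the verification block $j$, the tuple items with variable $v\in V_j$ contribute
\[
\omega_v\big(r_j\sigma_{j,c}+\mathbf 1[c\text{ owns }v]\cdot H_jy_v+\tau_{j,c}\big).
\]
If $c$ owns $v$, then the selector adds $\omega_vH_j(r_j-1-y_v)$, and $y_v$ cancels. The moment, selector count and name blocks are met by definition.

Finally, bin $c$ holds $\sum_iH_i\mu_{i,c}$ items of tuples that are not true. They come in pairs of total penalty $2$, so together they meet the penalty target exactly. The item $(\lambda,0)$ of a true tuple adds $\mathbf 1[\lambda\in F]$ to the penalty of bin $1$. \qed
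\end{proof}

The converse is the heart of the reduction.

\begin{lemma}
\label{lem:sound}
If a packing $\pi$ meets the targets for some $(\mu,\nu)$, then the Layered CSP instance is satisfiable.
\end{lemma}

\begin{proof}
Bin $c$ contains exactly $|V|/s$ selectors, and their names sum to a number with $|V|/s$ ones in its binary expansion. These names are distinct: otherwise we could merge two equal powers of two and write the number as a sum of fewer than $|V|/s$ powers of two, which is impossible. Hence bin $c$ contains one selector for each variable that it owns, and no other selector. This defines an assignment $y$ such that $\pi$ and $\pi_y$ agree on all selectors. By the moment blocks, $y$ has profile $(\mu,\nu)$. By Lemma~\ref{lem:complete}, the loads of $\pi$ and $\pi_y$ agree in every block except possibly the penalty.

We show by induction on $j=1,\ldots,m$ that $\pi$ and $\pi_y$ agree on all tuple items whose first false literal lies in layer $j$. Call a tuple item \emph{active} if its first $j-1$ literals are true. Every literal of layer $j$ occurs in exactly $H_j$ active items. By the induction hypothesis, the two packings agree on all items that are not active. Subtracting those items, we obtain:
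\begin{itemize}
\item[$(*)$] In every bin, the active items contribute the same amount under $\pi$ as under $\pi_y$ to each counting, level and verification block of layer $j$.
\end{itemize}

\emph{The linear equations.} For $v\in V_j$ and $c\in[s]$, let $n_{v,c}$ and $n'_{v,c}$ be the numbers of active items with $j$-th variable $v$ that lie in bin $c$ under $\pi_y$ and under $\pi$, respectively. Both numbers lie between $0$ and $r_jH_j$. Suppose that the owner $b$ of $v$ differs from $c$. Under $\pi_y$, an active item with variable $v$ can then reach bin $c$ only if its $j$-th literal is true, so $n_{v,c}\le H_j$. By $(*)$ for the counting block $(j,b)$, the numbers $n'_{v,c}$ of the $d_j$ variables in $V_j$ owned by $b$ sum to at most $d_jH_j$. Thus $|n'_{v,c}-n_{v,c}|\le d_jH_j$ whenever $c$ does not own $v$. By $(*)$ for the verification block, $\sum_v\omega_v(n'_{v,c}-n_{v,c})=0$. Lemma~\ref{lem:digits} now yields
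\begin{equation}
\label{eq:linear}
n'_{v,c}=n_{v,c}\qquad\text{for all } v\in V_j\text{ and } c\in[s].
\end{equation}

\emph{The convexity step.} Give an active item with $j$-th literal $(v,a)$ the cost $\rho\cdot(a-y_v)$, where
\[
\rho=\begin{cases}
2&\text{if the item lies in the bin that owns }v,\\
1&\text{if it lies in another bin,}\\
0&\text{if it is unused.}
\end{cases}
\]
Let $A_{b,c}$ be the contribution of the active items in bin $c$ to the level block $(j,b)$. By $(*)$, this number is the same for both packings. Together with~\eqref{eq:linear}, this shows that both packings have the same total cost, namely
\[
\sum_{b,c\in[s]}\big(1+\mathbf 1[b=c]\big)\Big(A_{b,c}-\sum_{v\in V_j\text{ owned by }b}y_v\,n_{v,c}\Big).
\]
For an item with $a<y_v$, the unique cheapest place is the bin that owns $v$. For an item with $a>y_v$, the unique cheapest option is to stay unused. An item with $a=y_v$ costs $0$ everywhere. The packing $\pi_y$ gives every active item its minimum cost. Since the totals are equal, so does $\pi$. Therefore the two packings agree on all active items with $a\ne y_v$, which completes the induction.

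It remains to consider the items of true tuples; the two packings agree on all others. Summing the counting blocks $(1,b)$ over $b$ shows that $\pi$ puts exactly $U$ of these items into bin $1$, as $\pi_y$ does. The other items of bin $1$ already meet its penalty target, so these $U$ items have penalty $0$. Each of them is thus of the form $(\lambda,0)$ with $\lambda\notin F$. There are only $U$ true tuples, so none of them is forbidden, and $y$ is satisfying. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:pack}]
By Lemmas~\ref{lem:complete} and~\ref{lem:sound}, the given instance is satisfiable if and only if the targets can be met for some choice of $(\mu,\nu)$. Let the \emph{radix} of a block be one more than its sum over all items. Discard each choice for which some target entry is at least the radix of its block, since such a target cannot be met. Encode the items and the remaining targets as integers in this mixed radix system. No carry occurs when items are added, so a set of items meets an encoded target if and only if it meets the target in every block. No item is the zero vector, so all encoded items are positive.

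There are $m(2s+3)+3$ blocks. By~\eqref{eq:radix}, the entries of the verification block $j$ are smaller than $R_j^{d_j}$, so its radix is at most $nR_j^{d_j}$. The radix of the name block is at most $n2^{|V|}$, and every other radix is at most $n^3$. Each encoded target is smaller than the product of all radices, which gives the claimed bound. Since $|V|\le n$ and $d_jH_j\le n$, all numbers have $n^{O(1)}$ bits and the primes can be found by trial division. The at most $n^{3ms}$ instances are therefore constructed in time $|\Lambda|^{O(1)}$. \qed
\end{proof}

\subsection{From Hyperclique to Layered CSP}
\label{sec:code}

A tuple contains only one variable from each layer, while Hyperclique has a constraint for every $h$ of its $K$ vertices. We therefore store the vertices with a little redundancy, so that any $h$ of them can be read from different layers. For this we use the subcube batch code of Ishai, Kushilevitz, Ostrovsky and Sahai~\cite{IKOS04}. We include a proof of the version that we need.

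Let $\ell\ge 1$ and $D=\binom h2$. Let $J=\{0,\ldots,\ell\}^D$ and $J^+=\{1,\ldots,\ell\}^D$. A \emph{codeword} is a map $z\colon J\to\mathbb Z_N$ whose values sum to zero on every axis-parallel line of $J$.

\begin{lemma}[cf.~\cite{IKOS04}]
\label{lem:batch}
Every map $J^+\to\mathbb Z_N$ extends to a codeword. Moreover, for any positions $p^1,\ldots,p^h\in J$, not necessarily distinct, there are pairwise disjoint sets $J_1,\ldots,J_h\subseteq J$ and signs $e_1,\ldots,e_h\in\{-1,1\}$ such that
\[
z(p^a)=e_a\sum_{q\in J_a}z(q)\qquad\text{for every codeword } z\text{ and every } a\in[h].
\]
\end{lemma}

\begin{proof}
Let $x\colon J^+\to\mathbb Z_N$, and let $q\in J$ have $f$ zero coordinates. Define $z(q)$ as $(-1)^f$ times the sum of $x(p)$ over all $p\in J^+$ that agree with $q$ in the non-zero coordinates of $q$. Then $z$ extends $x$. On every axis-parallel line, the value at coordinate $0$ is minus the sum of the other values, so $z$ is a codeword.

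For a position $p$ and a set $I$ of coordinates, let $J(p,I)$ be the set of all $q\in J$ that differ from $p$ exactly in the coordinates in $I$. Using the line equations once for each coordinate in $I$ gives
\[
z(p)=(-1)^{|I|}\sum_{q\in J(p,I)}z(q).
\]
Index the $D$ coordinates by the pairs $(a,a')$ with $1\le a<a'\le h$. Let $I_a$ be the set of coordinates $(a,a')$, with $a'>a$, in which $p^a$ and $p^{a'}$ agree. Put $J_a=J(p^a,I_a)$ and $e_a=(-1)^{|I_a|}$. To see that these sets are disjoint, let $a<a'$ and consider the coordinate $(a,a')$. It does not belong to $I_{a'}$, so every element of $J_{a'}$ agrees with $p^{a'}$ there. By the choice of $I_a$, every element of $J_a$ differs from $p^{a'}$ there. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:code}]
Identify the vertices with $\mathbb Z_N$, where we may assume $N\ge 2$. Choose $\ell$ with $(1+1/\ell)^D\le 1+\eta$, let $m=|J|=(\ell+1)^D$, and identify $J$ with $[m]$. Let $B=\lceil 1/\eta\rceil+1$ and $g_j=B^{m-j}$. None of these numbers depends on $K$. Let $w$ be the least multiple of $sg_1$ with $w\ell^D\ge K$. Then
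\begin{equation}
\label{eq:rate}
mw\le m\,(K/\ell^D+sg_1)\le(1+\eta)K+msg_1 .
\end{equation}

We introduce \emph{symbols} $z_u(j)\in\mathbb Z_N$ for $u\in[w]$ and $j\in J$, and we place $z_u(j)$ in layer $j$. Fix $K$ distinct pairs $(u_1,p_1),\ldots,(u_K,p_K)$ in $[w]\times J^+$. The symbol $z_{u_i}(p_i)$ stands for the $i$-th vertex of the hyperclique. We impose two kinds of constraints.
\begin{itemize}
\item For each $u\in[w]$, the map $z_u$ is a codeword.
\item For all $i_1<\cdots<i_h$ in $[K]$, take the sets $J_a$ and signs $e_a$ that Lemma~\ref{lem:batch} provides for $p_{i_1},\ldots,p_{i_h}$. The $h$ values $e_a\sum_{j\in J_a}z_{u_{i_a}}(j)$, for $a\in[h]$, are distinct and form an edge.
\end{itemize}
When the constraints of the first kind hold, those of the second kind say exactly that the $K$ symbols $z_{u_i}(p_i)$ form a hyperclique. By Lemma~\ref{lem:batch}, any values of these $K$ symbols can be extended to $w$ codewords. So the constraints are satisfiable if and only if a $K$-hyperclique exists. Since the sets $J_a$ are disjoint, every constraint reads at most one symbol from each layer.

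Next we divide the $w$ symbols of layer $j$ into bundles of $g_j$ symbols. Each bundle becomes a variable with domain size $r_j=N^{g_j}$. The number $d_j=w/(sg_j)$ is an integer, and we give $d_j$ of these variables to each owner. Every constraint still reads at most one variable from each layer. We declare a tuple $\lambda\in\Lambda$ forbidden if it contains all variables of some constraint, with values that violate this constraint. A true forbidden tuple exhibits a violated constraint. Conversely, if an assignment violates a constraint, then the true literals of its variables can be completed to a true tuple, and this tuple is forbidden. The Layered CSP instance is therefore equivalent to the given one.

Property (b) holds because $\sum_{i>j}g_i=(g_j-1)/(B-1)\le\eta g_j$. We have $\prod_jr_j^{sd_j}=N^{mw}$, so (c) follows from~\eqref{eq:rate} if $C_0\ge msg_1$. Furthermore, $|V|\le mw=O(1)$ and $|\Lambda|=O(N^{(1+\eta)g_1})$. There are $O(1)$ constraints, so after tabulating the edges we can compute $F$ in time $\widetilde O(N^h+|\Lambda|)$. Thus (a) and the time bound hold for a constant $C_0$ that is independent of $K$. \qed
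\end{proof}

\section{Packing and Scheduling Lower Bounds}
\label{sec:apps}

We now derive Theorem~\ref{thm:apps} and Corollary~\ref{cor:unary}. The reductions are routine; they equalize the targets by adding large items, a folklore step (see also~\cite{BDW26}). Each starts from an instance of $s$-Disjoint Subset Sum with $n$ integers. We delete the integers larger than $t$, so that the sum $\Sigma$ of the remaining ones is at most $nt$. We may assume that $t_1+\cdots+t_s\le\Sigma$, and we set $T=2\Sigma+1$. The constructed instances have at most $n+k$ jobs, and $T$ and $P$ are both $O(nt)$.

\subsection{Notation}

There are $k$ identical machines and a set of jobs with integer processing times $p_j$, to be scheduled without preemption. The load of a machine is the total processing time of its jobs. The problem $P_k||C_{max}$ asks to minimize the largest load, and $P_k||C_{min}$ asks to maximize the smallest load. We write $C_j$ for the completion time of job $j$. The constraint $d_j=d$ means that all jobs have the same due date $d$; we then let $U_j=1$ if $C_j>d$, and $U_j=0$ otherwise. In the remaining problems, the sum in the last field is to be minimized.

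\subsection{Problems with Exponent $k-1$}

\subsubsection{Bin Packing.}
Let $s=k-1$ and $t_k=\Sigma-(t_1+\cdots+t_{k-1})$. We add the $k$ \emph{large} integers $T-t_1,\ldots,T-t_k$ to the given ones, and call the resulting collection $\mathcal I$. Its sum is exactly $kT$.

\begin{lemma}
\label{lem:bins}
The collection $\mathcal I$ fits into $k$ bins of capacity $T$ if and only if the $(k-1)$-Disjoint Subset Sum instance is a yes-instance. Consequently, under Hypothesis~\ref{hyp}, $k$-Bin Packing has no $n^{O(1)}\cdot T^{k-1-\eps}$-time algorithm.
\end{lemma}

\begin{proof}
Given disjoint subsets with sums $t_1,\ldots,t_{k-1}$, the unused integers sum to $t_k$. Each of these $k$ sets fills a bin together with its large integer. Conversely, in a feasible packing every bin is full. Each large integer is at least $\Sigma+1>T/2$, so each bin contains exactly one of them, and the other integers in the bin of $T-t_c$ sum to $t_c$. Since $T=O(nt)$, the lower bound follows from Corollary~\ref{cor:exponent}. \qed
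\end{proof}

\begin{proof}[of Corollary~\ref{cor:unary}]
Given $\gamma>0$, fix $k\ge 2$ so large that the exponent of the assumed algorithm is at most $\gamma(k-1)/2$. By the reduction of Lemma~\ref{lem:bins}, $s$-Disjoint Subset Sum with $s=k-1$ can then be solved in time $n^{O(1)}\cdot t^{\gamma s/2}$. Now apply Corollary~\ref{cor:exponent} with $h=2$. \qed
\end{proof}

\subsubsection{Scheduling on identical machines.}
The same collection serves for all four objectives.

\begin{lemma}
\label{lem:sched}
Under Hypothesis~\ref{hyp}, none of $P_k||C_{max}$, $P_k||C_{min}$, $P_k|d_j=d|\sum U_j$ and $P_k||\sum p_jC_j$ has an $n^{O(1)}\cdot P^{k-1-\eps}$-time algorithm, and $P_k||C_{max}$ has no $(1+\delta)$-approximation scheme with running time $n^{O(1)}\cdot(1/\delta)^{k-1-\eps}$.
\end{lemma}

\begin{proof}
Take the integers of $\mathcal I$ as processing times, so that $P=kT$. By Lemma~\ref{lem:bins} and Corollary~\ref{cor:exponent}, it suffices to show that each algorithm would decide whether all loads can be made equal to $T$.

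This is the case if and only if the optimal $C_{max}$ is $T$, if and only if the optimal $C_{min}$ is $T$, and if and only if $\sum U_j=0$ can be achieved for $d=T$. For the fourth objective, an optimal schedule has no idle time. A machine with load $L$ then contributes $\frac12(L^2+\sum p_j^2)$, where the sum is over its jobs, regardless of their order. By strict convexity, the optimum equals $\frac12(kT^2+\sum_jp_j^2)$ exactly when all loads can be made equal.

Finally, run the approximation scheme with $\delta=1/(2T)$. If the optimum is $T$, it returns a schedule with largest load at most $T+\frac12$. Loads are integers, so this load is $T$. Otherwise every schedule has a load above $T$. \qed
\end{proof}

\subsection{A Problem with Exponent $k$}

In $P_k|d_j=d|\sum p_jU_j$, the late jobs play the role of the unused integers, so all $k$ machines can carry a target. The problem is also known as Multiple Subset Sum with equal capacities.

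\begin{lemma}
\label{lem:late}
Under Hypothesis~\ref{hyp}, $P_k|d_j=d|\sum p_jU_j$ has no $n^{O(1)}\cdot P^{k-\eps}$-time algorithm.
\end{lemma}

\begin{proof}
Let $s=k$. Create a job for each given integer, add $k$ large jobs with processing times $T-t_1,\ldots,T-t_k$, and set $d=T$. A schedule has $\sum p_jU_j\le P-kT$ if and only if the jobs that finish on time have total length exactly $T$ on each machine. Such a set of jobs contains at least one large job, because $\Sigma<T$, and at most one, because each is longer than $T/2$. The jobs that accompany the large job of length $T-t_c$ thus sum to $t_c$. Conversely, disjoint subsets with sums $t_1,\ldots,t_k$ give such a schedule. The claim follows from Corollary~\ref{cor:exponent}. \qed
\end{proof}

Lemmas~\ref{lem:bins},~\ref{lem:sched} and~\ref{lem:late} together prove Theorem~\ref{thm:apps}.

\section{Conclusion}

We have shown that the loads of $k-1$ bins can hold almost $(k-1)\log T$ independent bits, and that arbitrary constraints of bounded arity can be imposed on the symbols that these bits form, although each item enters only one bin. Under the Weak Hyperclique Hypothesis, the classical exponent $k-1$ is therefore optimal for every number of bins.

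Two questions remain. Our instances have $T^{c}$ items for a small constant $c>0$, so we do not exclude time $2^{o(n)}\cdot T^{k-1-\eps}$. Can this be done under a hypothesis that is compatible with subexponential algorithms for 3-SAT? Second, does a smaller exponent for $3$-Bin Packing imply an $n^{O(1)}\cdot t^{1-\eps}$-time algorithm for Subset Sum? Such a reduction would transfer every lower bound for Subset Sum to Bin Packing, whichever hypothesis it rests on.

\end{document}
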